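\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\acc}{acc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{ex}[theorem]{Example}

\title{Streaming and Query Complexity of Additive Graph Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that multi-pass streaming algorithms and query algorithms have polynomially equivalent power on graphs of bounded degree, for every parameter that is additive over components and Lipschitz in the edges. The equivalence preserves the approximation ratio, so every polynomial query lower bound for such a parameter gives a polynomial lower bound on passes times space. We also show that such a parameter can be estimated with constantly many passes and $n^{o(1)}$ space exactly when it can be estimated with constantly many queries. A matching classification of the two models was known for constraint satisfaction problems, by work of Yoshida (2011) and Fei, Minzer, and Wang (2025). Our proof adapts the expansion in acyclic partial permutations used by Campion Loth, Levet, Liu, Sundaram, and Yin (2023).
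\end{abstract}

\section{Introduction}

An \emph{additive parameter} is an isomorphism-invariant function $f\ge0$ on simple graphs of maximum degree at most $d$ that satisfies
\[f(G\sqcup H)=f(G)+f(H),\qquad f(K_1)=0,\qquad |f(G)-f(G-e)|\le1 .\]
Examples include maximum cut, matching number, vertex cover number, genus, and the number of edges that must be deleted to reach a planar or $3$-colorable graph.

There are two standard ways to estimate such a parameter with sublinear resources. A \emph{query algorithm} \cite{GR} inspects a few adjacency lists. A \emph{streaming algorithm} reads all the edges, possibly several times, but has little memory. A query is easily answered in a few passes. The converse is far from clear, since the memory of a streaming algorithm may depend on every edge.

Multi-pass lower bounds have therefore been proved one family of problems at a time, even where the query lower bound was long known. For instance, testing bipartiteness needs $\Omega(\sqrt n)$ queries \cite{GR}, while the polynomial pass--space lower bound for approximating maximum cut is a 2025 theorem of Fei, Minzer, and Wang \cite{FMW1}. They then found the multi-pass approximation threshold of every constraint satisfaction problem \cite{FMW2}. Like Yoshida's threshold for query algorithms \cite{Yoshida}, it is given by the basic linear program. This leaves a general question, which to our knowledge has been open: \emph{does every query lower bound for estimating a parameter of bounded-degree graphs carry over to multi-pass streaming?} We prove that it does for all additive parameters.

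Our starting point is an idea of Campion Loth, Levet, Liu, Sundaram, and Yin \cite{CLLSY}. They expand a permutation statistic over small partial permutations, and show that an acyclic partial permutation has the same probability in all conjugacy classes without short cycles. Low moments therefore cannot distinguish these classes. A properly edge-colored graph is a tuple of partial involutions, and renaming its vertices conjugates the tuple. We expand the probability of an algorithm's transcript over small sets of edges. Until some edge becomes influential, the only terms that matter are stars and pairs of disjoint edges, whose contribution does not depend on how the graph is connected. After that, the algorithm can be followed with few queries.

\medskip\noindent\textbf{Main Results.}
Let $\alpha\ge1$ and $0<\varepsilon\le1$. An \emph{$(\alpha,\varepsilon)$-streaming algorithm} receives a graph on vertex set $[n]$ with edge set $E$ and returns a value in $[f-\varepsilon|E|,\ \alpha f+\varepsilon|E|]$. An \emph{$(\alpha,\varepsilon)$-query algorithm} receives a graph on $m$ vertices and returns a value in $[f-\varepsilon m,\ \alpha f+\varepsilon m]$. Each must succeed with probability at least $2/3$.

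\begin{theorem}\label{thm:main}
Fix $d,\alpha,\varepsilon$. There is an integer $C$ with the following property. If an additive parameter has an $(\alpha,\varepsilon)$-streaming algorithm with $p(n)$ passes and $s(n)$ bits of memory, then it has an $(\alpha,9\alpha d\varepsilon)$-query algorithm that makes
\[O\big((p(m^C)\,s(m^C))^8\big)\]
queries on graphs with $m$ vertices.
\end{theorem}

Together with the easy converse, this shows that polylogarithmic passes and space achieve the same approximation ratios as polylogarithmically many queries, and likewise for $n^{o(1)}$ resources (Corollary~\ref{cor:equiv}). For constantly many passes we obtain a dichotomy.

\begin{theorem}\label{thm:dichotomy}
The following are equivalent for an additive parameter.
\begin{enumerate}
\item[(a)] For every $\varepsilon$, it has a $(1,\varepsilon)$-streaming algorithm with $O(1)$ passes and $n^{o(1)}$ space.
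\item[(b)] For every $\varepsilon$, it has a $(1,\varepsilon)$-query algorithm with $O(1)$ queries.
\item[(c)] For every $\varepsilon$, it has a $(1,\varepsilon)$-streaming algorithm with $O(1)$ passes and $O(\log n)$ space.
\end{enumerate}
If they fail, there are $\varepsilon,\gamma>0$ for which no $(1,\varepsilon)$-streaming algorithm has $O(1)$ passes and $O(n^\gamma)$ space.
\end{theorem}

Both theorems follow from a statement about arbitrary communication protocols, whose terms are defined in Section~\ref{sec:prelim}. Informally, $k$ players each hold one color class of a disjoint union of many graphs, together with about $\lambda$ isolated edges. An explorer is a query algorithm that starts at one vertex, and $X(G)$ is its expected output summed over all starting vertices.

\begin{theorem}\label{thm:lifting}
For each $k$ there is an integer $C_k$ with the following property. Let $\mathcal Y$ and $\mathcal N$ be families of $k$-colored graphs, all with the same profile and at most $m$ vertices, where $m\ge2$. Suppose a protocol with $c$ bits and $r$ turns separates $\mathcal Y$ from $\mathcal N$ on $\lambda$-noisy unions of $N$ graphs, where $\lambda\ge\max\{N,(mc)^{C_k}\}$. Then there is an explorer with $O_k(c)$ queries, radius $r+2$, and outputs in $[0,O_k(c^3\log 2c)]$ such that
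\[X(G)-X(H)\ge\frac{\lambda}{10N}\qquad\text{for all }G\in\mathcal Y,\ H\in\mathcal N.\]
\end{theorem}

\noindent\textbf{Related Work.}
Verbin and Yu \cite{VY} obtained one-pass lower bounds from the problem of distinguishing cycle types. Assadi, Kol, Saxena, and Yu \cite{AKSY} and Assadi and N \cite{AN} extended this approach to a limited number of passes. Our isolated edges play a role similar to the extra paths in \cite{AN}. The closest results to ours are \cite{FMW1,FMW2}. On the problems they treat, all these papers give better exponents than we do. What is new here is that nothing is assumed about the hard instances, so the transfer applies to every additive parameter at once. In the opposite direction, Monemizadeh, Muthukrishnan, Peng, and Sohler \cite{MMPS} simulated constant-query testers in one pass over a randomly ordered stream.

We use the method of \cite{CLLSY}, though none of its theorems. Two other ingredients are familiar. Replacing one component at a time and discarding third-order terms is Lindeberg's method, as in \cite{MOO}. Querying the coordinates that a protocol has singled out is the principle behind lifting theorems such as that of G\"o\"os, Pitassi, and Watson \cite{GPW}. Those theorems compose the problem with a gadget, whereas we only rename vertices and take disjoint unions.

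\medskip\noindent\textbf{Outline of Paper.}
Section~\ref{sec:prelim} fixes the models. Section~\ref{sec:partial} bounds the effect of a random partial matching on one player. Section~\ref{sec:single} computes the effect of one graph on the whole protocol and proves Theorem~\ref{thm:lifting}. Section~\ref{sec:parameters} deduces Theorems~\ref{thm:main} and~\ref{thm:dichotomy}, and Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Streaming and query algorithms}

A streaming algorithm sees the edges in an arbitrary order, which is the same in every pass. The graph may have isolated vertices. A query algorithm knows $m$ and may ask for the $j$th neighbor of any vertex. We count only passes, memory, and queries; computation and random bits are free.

\subsection{Colored graphs and protocols}

\begin{definition}
A \emph{$k$-colored graph} is a simple graph $G$ whose edges are partitioned into matchings $G_1,\dots,G_k$. The \emph{type} of a vertex is the set of colors of its edges. The \emph{profile} of $G$ consists of the numbers $|G_i|$ and, for each $T\subseteq[k]$ with $|T|\ge2$, the number $a_T$ of vertices of type $T$.
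\end{definition}

\begin{ex}
Two disjoint perfect matchings on $m$ vertices form a union of even cycles. The profile depends only on $m$, whatever the cycle lengths are.
\end{ex}

\begin{definition}
An \emph{explorer} is a randomized procedure started at a vertex $v$ of a $k$-colored graph. A query asks for the neighbor in a given color, if there is one, of a vertex already seen. The explorer recognizes vertices it has seen before but makes no other use of their identities. It has \emph{radius} $R$ if it only sees vertices within distance $R$ of $v$. We write $X(G,v)$ for its expected output and put $X(G)=\sum_vX(G,v)$.
\end{definition}

In particular, $X$ is additive over components.

A \emph{named edge} is an unordered pair of points of $[0,1]$. A \emph{random edge} is a pair of independent uniform points, and $\mu$ denotes its law.

\begin{definition}
The \emph{$\lambda$-noisy union} of $k$-colored graphs $G^1,\dots,G^N$ is the following input for $k$ players. Each vertex of $G^1\sqcup\dots\sqcup G^N$ receives an independent uniform \emph{name} in $[0,1]$. Player $i$ receives the union of the named edges of color $i$ with a Poisson process $Z_i$ of intensity $\lambda\mu$. The $Z_i$ are independent of each other and of the names.
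\end{definition}

We use the same symbol for a set of edges and the corresponding set of named edges. Since $G_i$ is a matching, its edges are independent random edges. We will use this fact repeatedly.

In a \emph{protocol}, the players write $c$ bits on a shared board, with the speaker of each bit fixed in advance. A bit is a measurable function of the speaker's input, the earlier bits, and public randomness. The board and the public randomness determine whether the protocol accepts. A \emph{turn} is a maximal run of bits with the same speaker. The protocol \emph{separates} $\mathcal Y$ from $\mathcal N$ if it accepts with probability at least $3/5$ whenever all the $G^l$ lie in $\mathcal Y$, and at most $2/5$ whenever they all lie in $\mathcal N$.

\section{Partial matchings and significant sets}\label{sec:partial}

In this section and the next, $k,m,c,r,\lambda$ are as in Theorem~\ref{thm:lifting}, and
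\[\eta=\frac1{100c},\qquad D=c\ln\frac1\eta,\qquad \theta=\lambda^{-1/20},\qquad \delta=\frac{8mD}{\lambda\theta^2}.\]
We write $x\lesssim y$ if $x\le(mc)^{O_k(1)}y$, with an exponent that does not depend on $C_k$. Thus $\delta\lesssim\lambda^{-9/10}$. We take $C_k$ large enough that $m\theta\le1/8$ and every geometric series below has ratio at most $1/2$.

\begin{definition}
A function on finite sets of named edges is \emph{smoothed} if it has the form $h(M)=\E\,\varphi(M\cup Z)$, where $\exp(-D)\le\varphi\le1$ and $Z$ is a Poisson process of intensity $\lambda\mu$. For a finite set $S$ of named edges, put
\[\partial^\pm_Sh(M)=\sum_{B\subseteq S}(\pm1)^{|S\setminus B|}h(M\cup B).\]
A nonempty $S$ is \emph{significant for $h$ at $M$} if $|\partial_S^-h(M)|>\theta^{|S|}\partial_S^+h(M)$.
\end{definition}

M\"obius inversion gives the expansion over partial matchings
\begin{equation}\label{eq:expand}
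h(M\cup B)=\sum_{S\subseteq B}\partial^-_Sh(M).
\end{equation}
We control its terms with a Poisson version of the standard level-$j$ inequality on the Boolean cube.

\begin{lemma}\label{lem:level}
Let $h$ be smoothed, let $M$ be fixed, and let $S$ consist of $j\ge1$ independent random edges. Then
\[\E\,\frac{(\partial_S^-h(M))^2}{\partial_S^+h(M)}\le 8\,j!\,(D/\lambda)^j\,h(M).\]
\end{lemma}

\begin{proof}
For a finite set $W$ of named edges, define a function on $\{\pm1\}^W$ by
\[u_W(x)=\varphi(M\cup\{e\in W:x_e=1\}),\]
and let $a_W$ be its mean. Hypercontractivity \cite[Chapter~9]{OD} states that $\sum_S t^{|S|}\hat u(S)^2\le\|u\|_{1+t}^2$ for $0\le t\le1$. Take $t=1/D$. Since $\exp(-D)\le u_W\le1$, the right side is at most $a_W^{2/(1+t)}\le a_W^{2-2t}\le8a_W^2$. Hence
\[\sum_{S\subseteq W,\ |S|=j}\frac{\hat u_W(S)^2}{a_W}\le8D^ja_W .\]
Now let $W$ be a Poisson process of intensity $2\lambda\mu$. A uniformly random subset of $W$ is distributed as $Z$, so $\E a_W=h(M)$. By the multivariate Mecke formula \cite[Theorem~4.4]{LP}, the left side has expectation
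\[\frac{(2\lambda)^j}{j!}\,\E\,\frac{\hat u_{W\cup S}(S)^2}{a_{W\cup S}},\]
where $S$ consists of $j$ random edges independent of $W$. Given $S$, the variables $\hat u_{W\cup S}(S)$ and $a_{W\cup S}$ have means $2^{-j}\partial_S^-h(M)$ and $2^{-j}\partial_S^+h(M)$. Jensen's inequality for the convex function $x^2/y$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $h$ be smoothed and let $M$ be fixed.
\begin{enumerate}
\item[(1)] A set of $j\le m$ independent random edges is significant at $M$ with probability at most $\delta^j$.
\item[(2)] If $|F|\le m$ and no subset of $F$ is significant at $M$, then $|h(M\cup F)/h(M)-1|\le8m\theta$.
\item[(3)] If $F$ consists of at most $m$ independent random edges, the bound in (2) fails with probability $\lesssim\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a significant set, the quotient in Lemma~\ref{lem:level} exceeds $\theta^{2j}h(M)$, so (1) follows from Markov's inequality. For (2), let $h^*=\max_{B\subseteq F}h(M\cup B)$. By \eqref{eq:expand}, every $B\subseteq F$ satisfies
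\begin{equation}\label{eq:small}
|h(M\cup B)-h(M)|\le\big((1+2\theta)^m-1\big)h^*\le4m\theta\,h^*\le h^*/2 .
\end{equation}
Thus $h^*\le2h(M)$, and (2) follows. Part (3) follows by summing (1) over the nonempty subsets of $F$.
\end{proof}

\section{The contribution of a single graph}\label{sec:single}

We first modify the protocol so that each bit is flipped, independently with probability $\eta$, before it is written. This changes acceptance probabilities by at most $1/100$.

Fix the public randomness and a \emph{background}, meaning a finite set of named edges for each player. Let $G$ be a $k$-colored graph with at most $m$ vertices and random names. Give player $i$ her background together with $G_i$ and $Z_i$, and let $\acc(G)$ be the acceptance probability.

\begin{proposition}\label{prop:single}
There are a function $\Phi$ of the profile and an explorer, obeying the bounds on queries, radius, and output in Theorem~\ref{thm:lifting}, such that every such $G$ satisfies
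\[\big|\acc(G)-\Phi(\text{profile of }G)-X(G)/\lambda\big|\lesssim\lambda^{-21/20}.\]
\end{proposition}

Given all the inputs, the probability that the transcript begins with a string $\tau$ is a product with one factor, $\eta$ or $1-\eta$, for each bit. Group the factors by speaker and average over the independent $Z_i$. Given the names of $G$, this probability becomes
\[\prod_{i=1}^kh_{\tau,i}(G_i),\]
where each $h_{\tau,i}$ is smoothed and does not depend on $G$. If player $i$ speaks after $\tau$, then
\begin{equation}\label{eq:step}
h_{\tau0,i}+h_{\tau1,i}=h_{\tau,i},\qquad h_{\tau b,i}\ge\eta\,h_{\tau,i},\qquad h_{\tau b,j}=h_{\tau,j}\quad(j\ne i).
\end{equation}
Put
\[\pi(\tau)=\prod_ih_{\tau,i}(\emptyset),\qquad w_\tau(G)=\prod_i\frac{h_{\tau,i}(G_i)}{h_{\tau,i}(\emptyset)} .\]
On strings of any fixed length, $\pi$ is the law of the transcript when $G$ is absent.

\subsection{Quiet transcripts}

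\begin{definition}
A named edge $e$ is a \emph{seed} for $(\tau,i)$ if $h_{\tau,i}(\{e\})>2h_{\tau,i}(\emptyset)$. A set $F$ of at most $m$ named edges is \emph{irregular} for $(\tau,i)$ if it contains two significant singletons or a significant set of size at least two, where significance is for $h_{\tau,i}$ at $\emptyset$. It is \emph{quiet} for $(\tau,i)$ if, for every prefix $\sigma$ of $\tau$ including $\tau$ itself, it contains no seed for $(\sigma,i)$ and is not irregular for $(\sigma,i)$.
\end{definition}

For edges of $G$ we omit $i$, which is always the color. Let $Q_\tau$ be the indicator that all the $G_i$ are quiet for $\tau$.

A seed is a significant singleton, and for a seed the quotient in Lemma~\ref{lem:level} exceeds $h_{\tau,i}(\emptyset)/3$. Lemmas~\ref{lem:level} and~\ref{lem:stable} therefore give, for each fixed $\tau$ and $i$,
\begin{equation}\label{eq:rare}
\mu(\text{seeds for }(\tau,i))\le24D/\lambda,\qquad
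\Pr[G_i\text{ is irregular for }\tau]\lesssim\delta^2\lesssim\lambda^{-9/5}.
\end{equation}
If $F$ is quiet and $h=h_{\tau,i}$, then at most one subset of $F$ is significant. That subset is a singleton, and its term in \eqref{eq:expand} is at most $h(\emptyset)$. Bounding the other terms as in \eqref{eq:small} gives $h^*\le2h(\emptyset)+h^*/2$, and so
\begin{equation}\label{eq:four}
h(B)\le4h(\emptyset)\qquad\text{for all }B\subseteq F.
\end{equation}

The next lemma is where only acyclic configurations survive.

\begin{lemma}\label{lem:quiet}
For each $\tau$ there is a function $\Phi_\tau$ such that
\[\big|\E[w_\tau(G)Q_\tau]-\Phi_\tau(\text{profile of }G)\big|\lesssim\lambda^{-7/5}.\]
\end{lemma}

\begin{proof}
Define
\[U_i(F)=\mathbf 1[F\text{ is quiet for }(\tau,i)]\,\frac{h_{\tau,i}(F)}{h_{\tau,i}(\emptyset)}-1,\qquad b_i(e)=U_i(\{e\}).\]
Write $U_i=U_i(G_i)$ and $L_i=\sum_{e\in G_i}b_i(e)$. Then $|U_i|\le3$ and $|b_i|\le1$. Applying Lemma~\ref{lem:level} to quiet edges and \eqref{eq:rare} to the others gives $\|b_i\|_2\lesssim\lambda^{-1/2}$. We claim that
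\begin{equation}\label{eq:linear}
\|U_i-L_i\|_2\lesssim\lambda^{-9/10}.
\end{equation}
Write $h=h_{\tau,i}$ and consider three events, which cover all cases.
\begin{itemize}
\item If $G_i$ is quiet, then $U_i-L_i$ is the sum of $\partial_S^-h(\emptyset)/h(\emptyset)$ over $S\subseteq G_i$ with $|S|\ge2$. For $|S|=j$, \eqref{eq:four} gives $\partial_S^+h(\emptyset)\le2^{j+2}h(\emptyset)$. By Lemma~\ref{lem:level}, the $L^2$ norm on this event is at most $\sum_{j\ge2}6m^j(2mD/\lambda)^{j/2}\lesssim\lambda^{-1}$.
\item If some edge $e_0\in G_i$ is a seed for a prefix of $\tau$, then $U_i=b_i(e_0)=-1$. Hence $|U_i-L_i|\le\sum_{e\ne e'}|b_i(e)b_i(e')|$, which has norm $\lesssim\lambda^{-1}$ by independence.
\item The event that $G_i$ is irregular for some prefix has probability $\lesssim\lambda^{-9/5}$, and $|U_i-L_i|\lesssim1$ always.
\end{itemize}
This proves \eqref{eq:linear}. In particular, $U_i$ and $L_i$ have $L^2$ norm $\lesssim\lambda^{-1/2}$.

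Now expand
\[\E[w_\tau(G)Q_\tau]=\sum_{I\subseteq[k]}\E\prod_{i\in I}U_i .\]
The terms with $|I|\le1$ depend only on the numbers $|G_i|$. If $|I|\ge2$, replace the $U_i$ by the $L_i$ one at a time. By \eqref{eq:linear} and Cauchy--Schwarz, the error is $\lesssim\lambda^{-9/10}\lambda^{-1/2}=\lambda^{-7/5}$. What remains is the sum of $\E\prod_{i\in I}b_i(e_i)$ over all choices of $e_i\in G_i$.

Suppose the $e_i$ have a common vertex. Since $G$ is simple, they form a star with distinct leaves. All such choices have the same expectation, and there are $\sum_{T\supseteq I}a_T$ of them. If $|I|=2$, every other choice is a pair of disjoint edges. These also share one expectation, and the profile determines their number.

If $|I|\ge3$, every other choice contains three edges with no common vertex. Each name then occurs in at most two of the three corresponding factors. Under this condition, the generalized H\"older inequality \cite{Finner} bounds the expected absolute value of their product by the product of their $L^2$ norms, which is $\lesssim\lambda^{-3/2}$. The remaining factors are bounded by $1$, and there are at most $m^k$ choices.
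\end{proof}

\subsection{Following the protocol from one edge}

Fix a string $\sigma$, an edge $e$ of $G$, and arbitrary names for the ends of $e$. The other names remain independent and uniform. Let $A_\sigma$ be the probability of acceptance, given all the names and given that the transcript begins with $\sigma$. Let $K^0$ consist of $e$ and the edges that meet it.

The following \emph{continuation procedure} maintains a string $\tau$ and sets $K_j\subseteq G_j$. Initially $\tau=\sigma$ and $K_j=K^0_j$. A vertex is \emph{revealed} if it lies on an edge of some $K_j$, and the procedure reads only the names of revealed vertices. If player $j$ speaks after $\tau$, it does the following.
\begin{enumerate}
\item Query color $j$ at every revealed vertex, unless this was done earlier. Let $P$ be the set of edges of $G_j\setminus K_j$ that have a revealed end.
\item Call a nonempty $S\subseteq P$ \emph{suspect} if, for $h=h_{\tau0,j}$ or $h=h_{\tau1,j}$, the probability that $S$ is significant at $K_j$ exceeds $\delta^{|S|/2}$. The probability is over uniform names for the unrevealed ends of $S$. While there is a suspect set, move one from $P$ to $K_j$, breaking ties by order of discovery.
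\item Append the bit $b$ to $\tau$ with probability $h_{\tau b,j}(K_j)/h_{\tau,j}(K_j)$.
\end{enumerate}
The procedure halts and rejects if some $K_j\setminus K_j^0$ would exceed $c$ edges. Otherwise it accepts when the completed transcript is accepting. Let $\widetilde A_\sigma$ be its acceptance probability given all the names.

\begin{lemma}\label{lem:follow}
The continuation procedure makes $O_k(c)$ queries, sees only vertices within distance $r+1$ of $e$, and satisfies $\E|A_\sigma-\widetilde A_\sigma|\lesssim\theta$.
\end{lemma}

\begin{proof}
The halting rule bounds the number of queries. A vertex revealed during a turn of player $j$ already has its edge of color $j$ in $K_j$. So the distance from $e$, initially at most one, grows by at most one in each turn.

For the last assertion, first run the procedure without the halting rule. At every stage, the unrevealed names are independent and uniform given its history. When Step 2 ends, no subset of $P$ is suspect. The probability that some subset of $P$ is significant at $K_j$, for either function, is therefore at most $2\sum_{l\ge1}(m\delta^{1/2})^l\lesssim\delta^{1/2}$.

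The edges of $G_j\setminus(K_j\cup P)$ are independent random edges, also after conditioning on the names on $P$. Apply Lemma~\ref{lem:stable}(2) to $P$ and then Lemma~\ref{lem:stable}(3) to these edges. Except with probability $\lesssim\delta^{1/2}$, we get
\[\left|\frac{h_{\tau b,j}(G_j)}{h_{\tau b,j}(K_j)}-1\right|\lesssim\theta\qquad(b=0,1).\]
Given the names, the protocol itself appends $b$ with probability $h_{\tau b,j}(G_j)/h_{\tau,j}(G_j)$. By \eqref{eq:step}, we can couple the two transcripts bit by bit, using the same names, so that they differ with probability $\lesssim\theta$.

It remains to show that the halting rule is rarely used. Fix $j$. The \emph{record} of a run consists of the final transcript, the sets $S_1,S_2,\dots$ moved to $K_j$, the bit at which each was moved, and which ends of its edges were revealed at that moment. At most $2^c(6mc)^u$ records have $u$ edges in total. Indeed, for each edge we specify its identity, its bit, one of three patterns of revealed ends, and whether it begins a new set.

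Fix a record in advance. For it to occur, each $S_l$ must be suspect at $K_j^0\cup S_1\cup\dots\cup S_{l-1}$, for the recorded prefix and pattern. This condition involves only the names on these edges and on $S_l$. Because $G_j$ is a matching and $S_l$ does not meet $e$, the names on $S_l$ are uniform and independent of the earlier ones. By Lemma~\ref{lem:stable}(1) and Markov's inequality, the condition holds with conditional probability at most $2\delta^{|S_l|/2}$. The record thus has probability at most $(2\delta^{1/2})^u$, and
\[\Pr\big[|K_j\setminus K_j^0|>c\big]\le\sum_{u>c}2^c(12mc\,\delta^{1/2})^u\le\sum_{u>c}(24mc\,\delta^{1/2})^u\lesssim\theta.\qedhere\]
\end{proof}

\subsection{From one graph to many}

\begin{proof}[Proof of Proposition~\ref{prop:single}]
For a nonempty string $\sigma$, let $\sigma^-$ be $\sigma$ without its last bit, and let $i(\sigma)$ be the speaker of that bit. Every set is quiet for the empty string. Splitting according to the first prefix at which quietness fails gives
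\begin{equation}\label{eq:split}
\acc(G)=\sum_{\tau\text{ accepting}}\pi(\tau)\,\E[w_\tau(G)Q_\tau]
+\sum_{\sigma\ne\emptyset}\pi(\sigma)\,\E[w_\sigma(G)(Q_{\sigma^-}-Q_\sigma)A_\sigma].
\end{equation}
By Lemma~\ref{lem:quiet}, the first sum is a function of the profile, up to an error $\lesssim\lambda^{-7/5}$.

For the second sum, note that $\sum_{\sigma\ne\emptyset}\pi(\sigma)=c$. If $Q_{\sigma^-}=1$, then $w_\sigma(G)\le4^k/\eta$ by \eqref{eq:step} and \eqref{eq:four}. For a subgraph $K$ of $G$, define
\[Y_\sigma(K)=\min\{w_\sigma(K),\,4^k/\eta\}\cdot\mathbf 1[K\text{ has no seed for a proper prefix of }\sigma].\]
Suppose that no $G_j$ is irregular for any prefix of $\sigma$. Then quietness can first fail at $\sigma$ only through a unique seed of color $i(\sigma)$, so
\[w_\sigma(G)(Q_{\sigma^-}-Q_\sigma)=Y_\sigma(G)\sum_{e\in G_{i(\sigma)}}\mathbf 1[e\text{ is a seed for }\sigma].\]
Both sides are always $\lesssim1$, so by \eqref{eq:rare} this substitution in \eqref{eq:split} costs $\lesssim\lambda^{-9/5}$.

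Now fix $\sigma$, an edge $e\in G_{i(\sigma)}$, and the names of its ends. For each $j$, the edges of $G_j\setminus K_j^0$ are random edges independent of $K_j^0$. By \eqref{eq:rare} and Lemma~\ref{lem:stable}(3), we have $\E|Y_\sigma(G)-Y_\sigma(K^0)|\lesssim\theta$. By Lemma~\ref{lem:follow}, we may also replace $A_\sigma$ by $\widetilde A_\sigma$ at a cost $\lesssim\theta$. Let $\mu_\sigma\le24D/\lambda$ be the measure of the seeds for $(\sigma,i(\sigma))$. Up to a total error $\lesssim\theta/\lambda=\lambda^{-21/20}$, the second sum in \eqref{eq:split} equals
\begin{equation}\label{eq:seeded}
\sum_{\sigma\ne\emptyset}\pi(\sigma)\,\mu_\sigma\sum_{e\in G_{i(\sigma)}}\E\big[Y_\sigma(K^0)\widetilde A_\sigma\ \big|\ e\text{ is a seed for }\sigma\big].
\end{equation}

The explorer samples a term of this sum. Started at $v$, it chooses a uniform length in $[c]$ and a string $\sigma$ of that length with law $\pi$. It returns $0$ if $\mu_\sigma=0$ or if $v$ has no edge of color $i(\sigma)$. Otherwise, let $e$ be that edge. The explorer draws the names on $e$ conditioned to form a seed, and runs the continuation procedure, drawing other names as they are revealed. It returns $\frac12c\lambda\mu_\sigma Y_\sigma(K^0)$ if the procedure accepts, and $0$ otherwise.

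The output is at most $12cD\,4^k/\eta=O_k(c^3\log2c)$, and Lemma~\ref{lem:follow} bounds the queries and the radius. Each edge has two ends, so $X(G)/\lambda$ equals \eqref{eq:seeded}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
We may assume both families are nonempty. Take any distributions $\nu_1$ on $\mathcal Y$ and $\nu_0$ on $\mathcal N$. Draw $N$ graphs independently, the first $l$ from $\nu_1$ and the rest from $\nu_0$. Let $P_l$ be the probability that the modified protocol accepts their noisy union. Then $P_N-P_0\ge0.18$.

Choose the public randomness and a uniform $l\in[N]$. As the background, take $l-1$ independent graphs from $\nu_1$ and $N-l$ from $\nu_0$, with random names. For independent $G\sim\nu_1$ and $H\sim\nu_0$, telescoping gives
\[\E[\acc(G)-\acc(H)]=(P_N-P_0)/N.\]
An explorer can make these choices without any queries, and then run the explorer of Proposition~\ref{prop:single} for the chosen background. The terms $\Phi$ cancel because the profiles agree. Since $N\le\lambda$, the remaining error is at most $0.01/N$ when $C_k$ is large. This explorer therefore satisfies
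\[\E[X(G)-X(H)]\ge0.17\,\lambda/N.\]

The left side depends on the law of $(G,H)$ only through its marginals, so such an explorer exists for every distribution on $\mathcal Y\times\mathcal N$. This set is finite up to isomorphism, and mixtures of explorers obey the same bounds. The minimax theorem now gives one explorer with a gap of at least $\lambda/(10N)$ for every pair.
\end{proof}

As a first consequence, protocols share the insensitivity to long cycles that \cite{CLLSY} found for moments.

\begin{corollary}[cf.\ {\cite[Theorem~1.1]{CLLSY}}]
Let $G$ and $H$ each consist of $k$ disjoint perfect matchings on $m$ vertices, with no cycle of length at most $2r+5$. If $\lambda\ge\max\{N,(mc)^{C_k}\}$, then no protocol with $c$ bits and $r$ turns separates $\{G\}$ from $\{H\}$.
\end{corollary}

\begin{proof}
All balls of radius $r+2$ in $G$ and $H$ are the same colored tree, so $X(G)=X(H)$ for every explorer of that radius.
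\end{proof}

\section{Additive parameters and a dichotomy for constantly many passes}\label{sec:parameters}

\subsection{Equivalence of the two models}

To apply Theorem~\ref{thm:lifting} to an ordinary graph, we must color it and give it a known profile.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Implied constants may depend on $d,\alpha,\varepsilon$. Put
\[k=\lceil100d^2/\varepsilon\rceil,\qquad N=m^{3C_k},\qquad n=(Nm)^3,\qquad \lambda=\varepsilon Nm/k,\qquad c=k\,p(n)s(n)+1 .\]
Thus $n=m^C$ with $C=9C_k+3$. If $c>m$ or $m$ is bounded, we read the entire input $G_0$. Otherwise $\lambda\ge\max\{N,(2mc)^{C_k}\}$, and we proceed in three steps.

\emph{Coloring.} Give the edges of $G_0$ independent uniform colors in $[k]$, and delete every edge that meets another edge of its color. The expected number of deletions is at most $d^2m/k$. So with probability at least $0.99$, the resulting $k$-colored graph $G$ has $|f(G)-f(G_0)|\le\varepsilon m$. By drawing colors only when needed, we answer a query to $G$ with $O(1)$ queries to $G_0$.

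\emph{Padding.} Let $\zeta>0$ be a small constant. From $O(1)$ random vertices, obtain estimates $\hat a_T$ of $a_T$ and $\hat e_i$ of $|G_i|$ that are all within $\zeta m$, with probability at least $0.99$. Set
\[a_T^*=\lceil\hat a_T+\zeta m\rceil\quad(2\le|T|\le d),\qquad e_i^*=\lceil\hat e_i+2^{k+2}\zeta m\rceil .\]
Form $G^+$ from $G$ by adding $a_T^*-a_T$ disjoint stars with center of type $T$ for each such $T$, and then isolated edges until color $i$ has $e_i^*$ edges. The stars use at most $3\cdot2^k\zeta m$ edges of each color, so this is possible. For small enough $\zeta$, at most $\varepsilon m$ vertices are added. Hence
\[|f(G^+)-f(G_0)|\le2\varepsilon m,\]
and the algorithm knows the profile of $G^+$ exactly.

\emph{Threshold tests.} Put $\Delta=6\alpha d\varepsilon m$ and fix a real number $t$. Consider the $k$-colored graphs with this profile, maximum degree at most $d$, and at most $2m$ vertices. Let $\mathcal Y$ consist of those with $f\ge t+\Delta$, and $\mathcal N$ of those with $\alpha f\le t-\Delta$. We construct a test that accepts if $G^+\in\mathcal Y$ and rejects if $G^+\in\mathcal N$. This is trivial if either family is empty.

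Given a noisy union, the players replace each name $x$ by $\lceil nx\rceil$. In each pass they feed their edges to the streaming algorithm in turn, writing its memory on the board. They accept if its output exceeds $Nt$. This protocol has $c$ bits and $kp(n)$ turns.

With probability $1-o(1)$, the integer names are distinct and there are at most $2\varepsilon Nm$ noise edges. The stream is then a valid input with at most $3dNm$ edges, and its parameter differs from $\sum_lf(G^l)$ by at most $2\varepsilon Nm$. A correct output is thus above $Nt$ for members of $\mathcal Y$ and below $Nt$ for members of $\mathcal N$. So the protocol separates the two families.

Theorem~\ref{thm:lifting} gives an explorer with outputs at most $B=O(c^3\log2c)$ and
\[\min_{\mathcal Y}X-\max_{\mathcal N}X\ge\frac{\varepsilon m}{10k}.\]
By additivity, $X(G^+)-X(G)$ is a known affine function of the profile of $G$, whose linear coefficients are $O(B)$. Therefore $X(G^+)$ is a known constant plus a sum over $v\in V(G)$ of expectations of variables of size $O(B)$, each of which can be sampled with $O(c)$ queries. By Chebyshev's inequality, $O(B^2)$ random vertices suffice to estimate $X(G^+)$ within $\varepsilon m/(25k)$, with any desired constant failure probability. This gives the test, at a cost of $O(cB^2)=O(c^8)$ queries.

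Run the test for the $O(1)$ multiples $t$ of $\varepsilon m$ with $|t|\le8\alpha dm$, and return the largest accepted $t$. With probability at least $0.9$, every step succeeds, and then
\[f(G^+)-\Delta-\varepsilon m\le t\le\alpha f(G^+)+\Delta .\]
Hence $f(G_0)-9\alpha d\varepsilon m\le t\le\alpha f(G_0)+9\alpha d\varepsilon m$.
\end{proof}

The converse is folklore. We include it because the two models measure error differently.

\begin{proposition}\label{prop:converse}
An $(\alpha,\varepsilon)$-query algorithm with $q(m)$ queries, where $q\ge1$ is nondecreasing, gives an $(\alpha,2\varepsilon)$-streaming algorithm with $O(q(dn))$ passes and $O(q(dn)\log n)$ space.
\end{proposition}

\begin{proof}
Number the $m=2|E|$ ends of edges in stream order. Identify each nonisolated vertex with the number of its first occurrence, and regard the other numbers as isolated vertices. This graph on $[m]$ has the same value of $f$. Each query to it can be answered in $O(1)$ passes, and its answer takes $O(\log n)$ bits to store.
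\end{proof}

Theorem~\ref{thm:main} and Proposition~\ref{prop:converse} combine as follows.

\begin{corollary}\label{cor:equiv}
Fix an additive parameter and $\alpha\ge1$. It has $(\alpha,\varepsilon)$-streaming algorithms with polylogarithmic passes and space for every $\varepsilon$ if and only if it has $(\alpha,\varepsilon)$-query algorithms with polylogarithmically many queries for every $\varepsilon$. The same holds with subpolynomial in place of polylogarithmic.
\end{corollary}

\begin{ex}
A theorem of Trevisan, presented in \cite{PR}, shows that for each $\alpha<2$ there are $d$ and $\varepsilon>0$ for which an $(\alpha,\varepsilon)$-query algorithm for the vertex cover number needs $\Omega(\sqrt m)$ queries. By Theorem~\ref{thm:main}, any streaming algorithm that approximates this number within a factor $\alpha<2$ has $p(n)s(n)\ge n^{\Omega(1)}$, even on graphs of bounded degree. The deduction uses nothing about Trevisan's hard instances.
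\end{ex}

\subsection{Constantly many passes}

The last step of the following proof is the standard link between constant-query estimation and continuity in neighborhood statistics; see \cite{Elek}.

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Proposition~\ref{prop:converse} shows that (b) implies (c), and (c) clearly implies (a). Fix $\varepsilon$, let $C$ be as in Theorem~\ref{thm:main} with $\alpha=1$, and put $\gamma=1/(20C)$. Suppose there is a $(1,\varepsilon)$-streaming algorithm with $O(1)$ passes and $O(n^\gamma)$ space. We construct a $(1,37d\varepsilon)$-query algorithm with $O(1)$ queries. This proves both that (a) implies (b) and the final assertion.

For large $m$, the algorithm in the proof of Theorem~\ref{thm:main} samples $O(m^{2/5})$ uniform vertices. It looks only within a constant distance $R$ of them and makes no use of vertex identities. The sampled balls are disjoint with probability $1-o(1)$. Up to $o(1)$ in total variation, its output law is thus determined by $m$ and the distribution $\beta(G)$ of the isomorphism type of a random rooted $R$-ball.

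Write $\bar f(G)=f(G)/|V(G)|$. Taking disjoint copies changes neither $\beta$ nor $\bar f$. If $\beta(G)=\beta(H)$, we may therefore assume that $G$ and $H$ have the same large number of vertices. Some output is then correct for both, so
\begin{equation}\label{eq:equal}
\beta(G)=\beta(H)\quad\Longrightarrow\quad|\bar f(G)-\bar f(H)|\le18d\varepsilon .
\end{equation}

Choose graphs $F_1,\dots,F_l$ whose vectors $\beta(F_j)$ form a basis for the span of all the $\beta(G)$. For any $G$ and $H$, write
\[\beta(G)-\beta(H)=\sum_jx_j\beta(F_j).\]
The $x_j$ are rational, and summing coordinates shows that $\sum_jx_j=0$. There is a constant $\rho>0$ such that $\|\beta(G)-\beta(H)\|_1\le\rho$ implies $\sum_j|x_j|\le\varepsilon$.

Form a disjoint union of copies of $G,F_1,\dots,F_l$ with vertex counts in the ratio $1:x_1^-:\dots:x_l^-$. Form another from $H,F_1,\dots,F_l$ in the ratio $1:x_1^+:\dots:x_l^+$. Here $x^\pm=\max\{\pm x,0\}$. The two unions have the same $\beta$. Applying \eqref{eq:equal} to them and using $0\le\bar f\le d$, we find that
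\[\|\beta(G)-\beta(H)\|_1\le\rho\quad\Longrightarrow\quad|\bar f(G)-\bar f(H)|\le18d\varepsilon(1+\varepsilon)+d\varepsilon\le37d\varepsilon .\]
The query algorithm estimates $\beta(G)$ within $\rho/2$ from $O(1)$ random balls. It then picks any graph $H$ with $\beta(H)$ within $\rho/2$ of the estimate and returns $m\bar f(H)$.
\end{proof}

\section{Conclusion}\label{section:conclusion}

We have shown that, for additive parameters of bounded-degree graphs, streaming complexity is governed by query complexity up to polynomial losses. Additivity lets us make each graph a very small part of the stream. The argument does not cover quantities such as expansion or minimum bisection, which disjoint unions destroy.

\begin{problem}
Does Theorem~\ref{thm:main} hold for every parameter that is Lipschitz in the edges?
\end{problem}

The exponent $\gamma$ in Theorem~\ref{thm:dichotomy} is small, whereas the lower bounds of \cite{AKSY,AN} for particular problems are close to linear.

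\begin{problem}
Can $n^{o(1)}$ in Theorem~\ref{thm:dichotomy}(a) be replaced by $n^{1-\Omega(1)}$?
\end{problem}

Finally, our constants deteriorate quickly with the number of colors, and hence with the degree.

\begin{problem}
Find the query model that matches multi-pass streaming on graphs of unbounded degree.
\end{problem}

\end{document}
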